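\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,framed,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Proofof}[1]{\medskip\noindent\textit{\textbf{Proof of #1:}}\quad}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\code}{\mathcal{C}}
\newcommand{\dist}{\mathcal{D}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\poly}{poly}

\title{Hardness of High-Breakdown Estimation of\\ Mean, Covariance and Regression}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study equivariant estimation of location, scatter and linear regression in $\R^n$ when an $\eta$ fraction of the sample is replaced by an adversary. Estimators that tolerate nearly half of the sample have been known since the 1980s, but no way is known to compute them in time polynomial in $n$. We show that the difficulty is shared by all equivariant estimators. Unless $\mathrm{NP}=\mathrm{RP}$, no polynomial-time equivariant estimator has a breakdown point bounded away from zero. If NP has no subexponential-time randomized algorithms, none has breakdown point $n^{-c}$, for a fixed $c>0$. For regression this holds under the classical definition of breakdown. For location and scatter we count a bias that is superexponential in the bit length of the clean sample as a breakdown. The main step is to show that a hyperplane containing a $1-\eta$ fraction of the points is hard to find, even when these points are in general position within it. As a corollary, sparse recovery is hard far inside the range in which the solution is unique.
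\end{abstract}

\section{Introduction}

Least squares, the sample mean and the sample covariance commute with changes of coordinates, and each of them can be ruined by one bad observation. Robust statistics has long looked for estimators that keep the first property and lose the second. The usual yardstick is the \emph{breakdown point} \cite{DH83}, the smallest fraction of a sample whose replacement can make the estimate arbitrarily bad. It requires no probabilistic model. The clean points only have to be in general position.

The first equivariant proposals were easy to compute but weak in high dimension. In $\R^n$, M-estimators of scatter and generalized M-estimators of regression have breakdown point at most about $1/n$ \cite{Mar76,MBY79}. A second generation has breakdown point close to $1/2$. It includes the Stahel--Donoho estimator \cite{Sta81,Don82}, least median of squares and least trimmed squares \cite{Rou84}, the minimum volume ellipsoid and minimum covariance determinant \cite{Rou85}, and S-estimators \cite{Dav87}. The known algorithms for these take time exponential in $n$. In practice they are replaced by resampling heuristics \cite{RV99}, which need not inherit their guarantees \cite{HO02}. This leaves the following question.

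\paragraph{Problem 1 [Efficient High Breakdown]} \emph{Is there an equivariant estimator that can be computed in time polynomial in the dimension and the sample size, and whose breakdown point does not tend to zero with the dimension?}

\medskip
Lai, Rao and Vempala \cite{LRV16} started from this tension between robustness and running time. Together with the independent work \cite{DKK16}, they showed that a constant fraction of malicious noise can be handled efficiently when the clean points come from a Gaussian or a distribution with bounded moments. Later algorithms have affine-invariant guarantees for mean, covariance and regression \cite{KS17,KKM18,BP21}, provided that the fourth moments are bounded relative to the covariance and that this bound has a sum-of-squares certificate. Hopkins and Tiegel \cite{HT26} removed the need for a certificate, at the price of a polynomial factor in $n$. All of these results assume something about the clean data, so they do not settle Problem 1.

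On the negative side, Bernholt \cite{Ber06} proved that several specific high-breakdown estimators are NP-hard to compute. This does not exclude other estimators. Khachiyan \cite{Kha95} proved NP-hardness of finding a hyperplane that contains many points of a given set. The closest work to ours is that of Hardt and Moitra \cite{HM13}. They gave an algorithm that recovers a $d$-dimensional subspace holding more than a $d/n$ fraction of the points, and showed that improving this fraction is hard under the Small Set Expansion Hypothesis. Hopkins and Li \cite{HL19} derived hardness of robust mean estimation from a strengthened, ``unique'' form of that hypothesis. Bhattiprolu, Guruswami, Lee and Ren \cite{BGLR25} proved that the sparsest vector in a real subspace is NP-hard to approximate within any constant.

Hardness of approximation is not enough for Problem 1. A high-breakdown estimator promises nothing unless the clean points are in general position. In the language of codes, we therefore need hardness of decoding from a number of errors that is a \emph{small} fraction of the minimum distance. The classical hardness results for decoding with such a promise need more errors than half the distance \cite{DMS03}.

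In this paper we prove hardness in the required range, and answer Problem 1 in the negative. To our knowledge, this is the first result that excludes all efficient high-breakdown equivariant estimators under a standard complexity assumption.

\paragraph{Model.}
A sample $X$ is a list of $m$ rational points in $\R^n$, and $\langle X\rangle$ is its bit length. An \emph{$\eta$-corruption} of $X$ is obtained by replacing at most $\eta m$ of its points by arbitrary rational points. We consider three kinds of estimators.
\begin{description}
\item[Regression] The points are pairs $(u,h)\in\R^{n-1}\times\R$, and the output is an affine function of $u$. The estimator is \emph{equivariant} if scaling the responses $h$ scales the output, and adding an affine function of $u$ to the responses adds it to the output. The sample is in \emph{general position} if every $n$ of the points $u$ are affinely independent.
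\item[Location] The output is a point $T(X)$. It is equivariant if $T(GX+b)=GT(X)+b$ for all invertible $G$ and all $b$. The sample is in general position if no hyperplane contains $n+1$ of its points.
\item[Scatter] The output is a symmetric matrix $S(X)$. It is equivariant if $S(GX+b)=GS(X)G^T$. General position is as for location.
\end{description}
An estimator \emph{tolerates noise $\eta$} if for every $X$ in general position there is a number $B(X)$ such that, on every $\eta$-corruption of $X$, the output has norm at most $B(X)$. For scatter, the smallest eigenvalue must also be at least $1/B(X)$. This is the classical condition that the breakdown point exceed $\eta$. For location and scatter we also require
\begin{equation}\label{eq:bias}
B(X)\le 2^{\poly(\langle X\rangle)}.
\end{equation}
This is a mild condition. The usual breakdown proofs, such as those in \cite{LR91}, give bounds in terms of the size of the coordinates of $X$ and the volume of the smallest simplex spanned by its points, and these are of the form \eqref{eq:bias}.

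Estimators may be randomized. In that case equivariance is meant in distribution, and the bound must hold with probability $1-1/n^2$ for each corruption. An estimator runs in polynomial time if its output on $Y$ can be computed to within $2^{-P}$ in time $\poly(\langle Y\rangle,P)$.

\subsection{Main results}

An algorithm only has to work for large $n$ and for one sample size $m=m(n)\ge 2n$, computable in polynomial time. We call a task \emph{intractable} if both of the following hold.
\begin{enumerate}
\item[(a)] If the task can be done in randomized polynomial time for some constant $\eta>0$ and some $m=O(n)$, then $\mathrm{NP}=\mathrm{RP}$.
\item[(b)] If for every $c>0$ it can be done in randomized polynomial time with $\eta=n^{-c}$ and some $m=\poly(n)$, then $\mathrm{NP}\subseteq\mathrm{BPTIME}(2^{N^\gamma})$ for every $\gamma>0$, where $N$ is the input length.
\end{enumerate}
In particular, under the randomized Exponential Time Hypothesis there is a $c>0$ for which an intractable task cannot be done in polynomial time with $\eta=n^{-c}$.

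\begin{theorem}[Exact fit]\label{thm:fit}
The following task is intractable. We are given a regression sample $(u_i,h_i)_{i\le m}$ in general position, with the promise that some affine function $f$ satisfies $h_i=f(u_i)$ for all but $\eta m$ indices. We must find $f$.
\end{theorem}

The function $f$ is unique as soon as $\eta<1/4$. The task is easy for $\eta=O(\log n/n)$, since $n$ random points are then all clean with probability $1/\poly(n)$. So under the assumption in (b), the largest noise level that can be handled efficiently is $n^{-\Theta(1)}$.

\begin{theorem}[Regression]\label{thm:reg}
Equivariant regression that tolerates noise $\eta$ is intractable. This holds even if the adversary may change only the responses.
\end{theorem}

\begin{theorem}[Location and scatter]\label{thm:loc}
Equivariant estimation of location that tolerates noise $\eta$ is intractable. So is equivariant estimation of scatter.
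\end{theorem}

The next theorem does not assume equivariance. It concerns the model of \cite{LRV16}, in which each point comes from a distribution $\dist$ with probability $1-\eta$ and is arbitrary otherwise. Let $\mu$ and $\Sigma$ be the mean and covariance of $\dist$. An affine-invariant guarantee has the form
\[
|\ip{v}{\hat\mu-\mu}|\le B\sqrt{v^T\Sigma v}\ \text{ for all }v,\qquad\text{or}\qquad B^{-1}\Sigma\preceq\hat\Sigma\preceq B\Sigma .
\]

\begin{theorem}[Agnostic mean and covariance]\label{thm:agn}
Fix $\eta,\delta_0\in(0,1/2)$. Consider the finitely supported distributions $\dist$ on $\Q^n$ under which every hyperplane has probability $1$ or at most $\delta_0$. Suppose an algorithm uses $\poly(n)$ samples and time polynomial in their bit length, and for every such $\dist$ achieves one of the two guarantees above with probability $1-1/n^2$, for some finite $B=B(\dist)$. Then $\mathrm{NP}=\mathrm{RP}$.
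\end{theorem}

The covariance in our hard instances is singular. For the mean, a small failure probability is needed, because a single sample meets the guarantee with probability $1-\eta$.

Finally, if every $n$ columns of a matrix $K$ are independent, then $Ke$ determines any vector $e$ with at most $n/2$ nonzero entries \cite{DE03}. This does not help to compute $e$.

\begin{corollary}[Sparse recovery]\label{cor:sparse}
The following task is intractable. We are given a rational $(m-n)\times m$ matrix $K$ in which every $m-n$ columns are independent, and the vector $Ke$, where $e$ has at most $\eta m$ nonzero entries. We must find $e$.
\end{corollary}

We have made no attempt to optimize constants, and those in the proofs are very large.

\section{Main Ideas}

Theorem \ref{thm:fit} is a statement about decoding. We need a real linear code with one sparse word, which is hard to find, such that every other word (up to scaling) is denser by a large factor. Given such a code, a random sparse combination of coordinates usually misses the sparse word and almost always hits any other word. These combinations are our data points. Appending random coordinates puts them in general position.

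We reduce from Exact Cover: given $A\in\{0,1\}^{N\times N}$, find $z\in\{0,1\}^N$ with $Az=\mathbf 1$. This problem is NP-complete \cite{Kar72}. We first encode a solution as a Boolean vector $y^*$ of weight $N$ in a subspace $C$. The subspace lies in the kernel of a sparse random matrix, with enough columns that such a vector exists, but barely so. As a result, no nonzero vector of $C$ has weight much below $N$. More importantly, every subspace of $C$ of dimension about $k$ has support larger than $N$ by a power of $k$.

We then pass to the linear functionals on forms of degree $k$ that vanish on the equations of $C$ and on the Boolean equations. These are symmetric tensors of order $k$, and $(y^*)^{\otimes k}$ is one of them, with weight $N^k$. Any other such tensor must involve at least $k$ independent directions, because on fewer directions the Boolean equations can be solved completely in degree $k$. So many more than $N$ of its slices are again not powers of $y^*$. The same reasoning applies to those slices. We gain a power of $k$ at each of $k/2$ levels, for a total gap of $k^{\Omega(k)}$ in dimension $N^{O(k)}$. Constant $k$ gives part (a), and $k=N^\gamma$ gives part (b).

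Several ingredients are borrowed. Codes with many words just above the minimum distance are used in \cite{DMS03}. Combining tensor codes with the support of two-dimensional subspaces is due to Austrin and Khot \cite{AK14}, and was carried over to the reals in \cite{BGLR25}. Our bound on the distance is the unique-neighbor argument for expander codes \cite{SS96}. That moment data of low rank come from actual points is a theme of \cite{CF96}. Uniqueness comes from the isolation lemma \cite{MVV87}. What we add is the recursion on slices, which keeps the sparse word unique while the gap grows, and the bound on the support of subspaces of large dimension.

For regression, it is classical that equivariance and high breakdown force an exact fit \cite{RL87}. Location is less direct, because the estimator only returns one point close to the hidden hyperplane. We round this point to an exact point of small bit length by simultaneous Diophantine approximation, as in \cite{FT87}. We then eliminate one unknown and repeat.

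\subsection{Algorithms}

Throughout, $k_0\le k\le N$, where $k_0$ is a large absolute constant. The first routine builds the code. Its words are linear functionals $\Lambda$ on the real forms of degree $k$ in variables $y_1,\dots,y_M$. We identify $\Lambda$ with the tensor whose entries are $\Lambda(y_{a_1}\cdots y_{a_k})$, for $(a_1,\dots,a_k)\in[M]^k$. Evaluation at a point $y$ is then the tensor $y^{\otimes k}$.

\begin{framed}
\noindent\textbf{Algorithm 1:} \textsc{BuildCode}$(A,k)$
\begin{enumerate}
\item Let $\Delta=\lceil 6000\log N/\log k\rceil$, $J=N(3k)^\Delta$ and $M=2NJ$. Index the coordinates of $\R^M$ by triples $(i,v,c)\in[N]\times\{0,1\}\times[J]$.
\item Let $H$ be a matrix with $M$ columns and $\Delta$ groups of $kN$ rows, initially zero. For each column and each group, \emph{pick} two rows of the group independently and uniformly. Add $+1$ in the first and $-1$ in the second.
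\item Choose $\omega\in[2M]^M$ and $W\in[2MN]$ uniformly.
\item Put $\sigma_i(y)=\sum_{v,c}y_{i,v,c}$, \ $z_i(y)=\sum_c y_{i,1,c}$ and $\sigma=\sigma_1$. Let $C$ be the set of $y\in\R^M$ with
\[
Hy=0,\qquad \sigma_i(y)=\sigma(y)\ \text{ for all }i,\qquad Az(y)=\sigma(y)\mathbf 1,\qquad \ip{\omega}{y}=W\sigma(y).
\]
\item For $j\ge1$, let $\code_j$ be the space of functionals on forms of degree $j$ that vanish on all multiples of the linear forms defining $C$, and on all multiples of the quadrics $y_a(y_a-\sigma)$. \textbf{Return} a rational basis of $\code_k$.
\end{enumerate}
\end{framed}

Since $N^{6000}\le k^\Delta\le N^{6001}$, we have $M\le N^{O(1)}$ with an absolute constant in the exponent. The routine takes time $M^{O(k)}$, by Gaussian elimination. For large $k_0$ we also have
\begin{equation}\label{eq:M}
M=2N^2\cdot3^\Delta\cdot k^\Delta\le k^{1.001\Delta},
\end{equation}
because $2N^2\le N^3\le k^{\Delta/2000}$ and $3\le k^{1/2000}$.

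The second routine turns a distribution on pairs $(x,r)\in\Z^q\times\Z$ into a regression sample in $\R^n$.

\begin{framed}
\noindent\textbf{Algorithm 2:} \textsc{DrawPoints}$(n,m)$

\smallskip\noindent For $i=1,\dots,m$, independently:
\begin{enumerate}
\item Draw $(x,r)$ until $x_1\ne0$.
\item Let $u_i\in\Q^{n-1}$ be $(x_2/x_1,\dots,x_q/x_1)$, followed by $n-q$ independent uniform integers from $[4^m]$. Let $h_i=r/x_1$.
\end{enumerate}
\textbf{Return} $(u_i,h_i)_{i\le m}$.
\end{framed}

\section{A Code with One Sparse Word}

The weight $\wt(\cdot)$ of a vector or tensor is its number of nonzero entries. The support of a subspace is the set of coordinates that do not vanish identically on it. A \emph{Boolean point} is a vector $y\in C\cap\{0,1\}^M$ with $\sigma(y)=1$. It has a single $1$ for each $i\in[N]$, so its weight is $N$, and $z(y)$ solves the Exact Cover instance.

\begin{theorem}\label{thm:code}
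Suppose $Az=\mathbf 1$ has a Boolean solution. With probability at least $1/(12MN)$, there is exactly one Boolean point $y^*$, and every $\Lambda\in\code_k$ that is not a multiple of $(y^*)^{\otimes k}$ has
\[
\wt(\Lambda)\ge k^{k/50}N^k .
\]
\end{theorem}

We need three lemmas, which are proved after the theorem.

\begin{lemma}\label{lem:exist}
Fix $z\in\{0,1\}^N$. With probability at least $1/e$, there is $c\in[J]^N$ such that the columns of $H$ indexed by $(i,z_i,c_i)$, $i\in[N]$, sum to zero.
\end{lemma}

\begin{lemma}\label{lem:support}
With probability at least $0.99$, both of the following hold.
\begin{enumerate}
\item[(i)] Every nonzero subspace of $\ker H$ has support larger than $Nk^{-0.002}$.
\item[(ii)] Every subspace of $\ker H$ of dimension at least $k^{0.3}+1$ has support larger than $Nk^{0.05}$.
\end{enumerate}
\end{lemma}

For $\Lambda\in\code_j$, let
\[
E(\Lambda)=\big\{(\Lambda(y_a\,p))_{a\in[M]}\ :\ p\text{ is a form of degree }j-1\big\}.
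\]
This is a subspace of $C$, because $\Lambda(\ell p)=0$ for each linear form $\ell$ defining $C$.

\begin{lemma}\label{lem:rank}
Suppose $y^*$ is the only Boolean point. If $\Lambda\in\code_j$ and $\dim E(\Lambda)\le j-1$, then $\Lambda$ is a multiple of $(y^*)^{\otimes j}$.
\end{lemma}

\Proofof{Theorem \ref{thm:code}}
Apply Lemma \ref{lem:exist} to a solution $z$. With probability at least $1/3$, its conclusion and that of Lemma \ref{lem:support} both hold. Then the set of $y\in\{0,1\}^M$ that satisfy $\sigma(y)=1$ and all equations of $C$ except the last is nonempty. The isolation lemma \cite{MVV87} states that for a nonempty subset of $\{0,1\}^M$ and uniform $\omega\in[2M]^M$, the minimum of $\ip{\omega}{y}$ is attained only once with probability at least $1/2$. This minimum equals $W$ with probability $1/(2MN)$. When all of this happens, there is exactly one Boolean point $y^*$.

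Call $\Lambda\in\code_j$ \emph{stray} if it is not a multiple of $(y^*)^{\otimes j}$. Let $w_j$ be the least weight of a stray element of $\code_j$. Let $d_r$ be the least support size of a subspace of $\ker H$ of dimension at least $r$. Since $\code_1=C$, we have $w_1\ge d_1$. We claim that
\begin{equation}\label{eq:rec}
w_j\ge d_{j-1}\,w_{j-1}\qquad\text{for }j\ge2 .
\end{equation}
Let $\Lambda\in\code_j$ be stray. Its slices $\Lambda_a(p)=\Lambda(y_a\,p)$ belong to $\code_{j-1}$, and $\wt(\Lambda)=\sum_a\wt(\Lambda_a)$. Consider
\[
U=\big\{(\Lambda_a(p))_{a\in[M]}\ :\ p\text{ is a form of degree }j-1\text{ with }p(y^*)=0\big\}\subseteq E(\Lambda).
\]
Only one linear condition is imposed on $p$, so Lemma \ref{lem:rank} gives $\dim U\ge\dim E(\Lambda)-1\ge j-1$. Hence $|\supp U|\ge d_{j-1}$. If $a\in\supp U$, then $\Lambda_a$ is nonzero on some form that vanishes at $y^*$, so $\Lambda_a$ is stray. This proves \eqref{eq:rec}.

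It follows that $w_k\ge d_1\cdot d_1d_2\cdots d_{k-1}$. By Lemma \ref{lem:support}, all $k$ factors exceed $Nk^{-0.002}$, and at least half of them exceed $Nk^{0.05}$. Therefore $w_k\ge N^kk^{0.024k}\ge k^{k/50}N^k$. \qed

\Proofof{Lemma \ref{lem:exist}}
The columns of $H$ are independent and identically distributed. Each is the difference of two independent copies of an integer random vector, so its characteristic function $\varphi$ is nonnegative. Let $p_j$ be the probability that $j$ independent columns sum to zero. Then $p_j=\int\varphi^j$, where the integral is over the uniform probability measure on the torus. By Fourier inversion, the sum takes any given value with probability at most $p_j$. By Jensen's inequality, $p_j\le p_N^{j/N}$ for $0\le j\le N$.

Within one group, $N$ columns sum to zero exactly when two independent, identically distributed random multisets of $N$ rows are equal. The number of such multisets is at most $\binom{kN+N}{N}\le(e(k+1))^N\le(3k)^N$. Hence $p_N\ge(3k)^{-N\Delta}$, and $\theta:=Jp_N^{1/N}\ge N$.

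Let $Z$ be the number of $c\in[J]^N$ for which the sum is zero, so that $\E Z=\theta^N$. If $c$ and $c'$ differ in exactly $j$ places, both sums are zero with probability at most $p_Np_j$. Therefore
\[
\E Z^2\le \E Z\cdot\sum_{j=0}^N\binom Nj J^jp_j\le\theta^N(1+\theta)^N ,
\]
and $\Pr(Z>0)\ge(\E Z)^2/\E Z^2\ge(1+1/\theta)^{-N}\ge1/e$. \qed

\Proofof{Lemma \ref{lem:support}}
A set $S$ of $s$ columns makes $2\Delta s$ picks. Let $\rho(S)$ be $2\Delta s$ minus the number of distinct rows picked. We first show that with probability at least $0.99$, every nonempty $S$ satisfies
\begin{equation}\label{eq:expand}
|S|\le Nk^{x}\ \Longrightarrow\ \rho(S)<\kappa\Delta|S|
\end{equation}
for each of the three pairs $(x,\kappa)=(-0.002,\,1)$, $(-0.25,\,0.802)$ and $(0.05,\,1.066)$.

Expose the picks of $S$ one at a time. Each repeats an earlier row with conditional probability at most $2s/(kN)\le2k^{x-1}$, and $\rho(S)$ is the number of repeats. By \eqref{eq:M}, the probability that some set of size $s$ violates \eqref{eq:expand} is at most
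\[
M^s\cdot 2^{2\Delta s}\,(2k^{x-1})^{\kappa\Delta s}\le\big(16\,k^{1.001-\kappa(1-x)}\big)^{\Delta s}.
\]
For all three pairs, $\kappa(1-x)\ge1.002$. So for large $k_0$ the bound is at most $2^{-\Delta s}$. We sum over $s\ge1$ and use $\Delta\ge6000$.

Assume \eqref{eq:expand}. Let $U$ be a nonzero subspace of $\ker H$, with support $S$ of size $s$. Each coordinate $y_a$ with $a\in S$ is a nonzero linear function on $U$. No row is picked exactly once by $S$, since its equation would read $y_a=0$ on $U$. So at most $\Delta s$ rows are picked, and $\rho(S)\ge\Delta s$. The first pair in \eqref{eq:expand} now gives (i).

For (ii), suppose $\dim U\ge k^{0.3}+1$ and $s\le Nk^{0.05}$. Partition $S$ into classes, putting $a$ and $b$ in the same class if $y_a$ and $y_b$ are proportional on $U$. If some class has more than $Nk^{-0.25}$ members, replace $U$ by the subspace on which that class vanishes, and recompute $S$ and the classes. This lowers the dimension by one and removes more than $Nk^{-0.25}$ elements from the support, so it can happen fewer than $k^{0.3}$ times. We may therefore assume that $U\ne0$, that $s\le Nk^{0.05}$, and that every class has at most $Nk^{-0.25}$ members.

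Let $n_2$ be the number of rows picked exactly twice by $S$. The two picks of such a row come from the same column, or from columns $a,b$ with $y_a=\pm y_b$ on $U$. In both cases they lie in one class and contribute a repeat to it. Applying the second pair in \eqref{eq:expand} to each class gives $n_2<0.802\Delta s$. Every other picked row is picked at least three times. So the number of picked rows is at most
\[
n_2+\frac{2\Delta s-2n_2}{3}<0.934\,\Delta s .
\]
Thus $\rho(S)>1.066\Delta s$, which contradicts the third pair in \eqref{eq:expand}. \qed

\Proofof{Lemma \ref{lem:rank}}
Let $E=E(\Lambda)$ and $t=\dim E$, so that $j\ge t+1$. If a linear form $\ell$ vanishes on $E$, then $\Lambda(\ell p)=0$ for all $p$. Hence $\Lambda(F)$ depends only on the restriction of the form $F$ to $E$, and we work with forms on $E$. If $t=0$, then $\Lambda=0$. Assume $t\ge1$.

Suppose first that $\sigma$ vanishes on $E$. Then $\Lambda$ vanishes on the multiples of every $y_a^2$. Choose $t$ coordinates that form a basis of the linear forms on $E$. Every monomial of degree $j>t$ in them is divisible by a square, so $\Lambda=0$.

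Otherwise, choose coordinates $y_{a_1},\dots,y_{a_{t-1}}$ that form a basis together with $\sigma$. For $b\in\{0,1\}^{t-1}$, let $u_b\in E$ be the point with $\sigma=1$ and $y_{a_i}=b_i$ for all $i$. Replacing $y_{a_i}^2$ by $\sigma y_{a_i}$ in a form of degree $j$ changes neither its value under $\Lambda$ nor its values at the points $u_b$. After all such replacements the form is multilinear in the $y_{a_i}$, and so it is determined by its values at the $u_b$. Hence there are numbers $\lambda_b$ with
\[
\Lambda(F)=\sum_b\lambda_bF(u_b)\qquad\text{for every form $F$ of degree }j .
\]
Let $I_b=\prod_{i:b_i=1}y_{a_i}\prod_{i:b_i=0}(\sigma-y_{a_i})$. This form has degree $t-1$, equals $1$ at $u_b$, and vanishes at the other $u_{b'}$. For every $a\in[M]$,
\[
0=\Lambda\big(y_a(y_a-\sigma)\,I_b\,\sigma^{j-t-1}\big)=\lambda_b\,(u_b)_a\big((u_b)_a-1\big).
\]
So if $\lambda_b\ne0$, then $u_b\in E\subseteq C$ is a Boolean point, and $u_b=y^*$. \qed

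\section{Exact Fit and Regression: Theorem \ref{thm:fit} and Theorem \ref{thm:reg}}

From now on we use the parameters
\[
\eps=k^{-k/100},\qquad \delta=2e^{-1/(2\eps)},\qquad n=2M^k .
\]
For a vector $\beta\in\{0,1\}^q$, let $f_\beta(u)=\beta_1+\sum_{j=2}^q\beta_ju_{j-1}$, where $u_{j-1}$ denotes a coordinate of $u\in\R^{n-1}$.

\begin{definition}
A distribution of $(x,r)\in\Z^q\times\Z$ \emph{hides} $\beta\in\{0,1\}^q$ if
\[
\Pr\big(r\ne\ip{\beta}{x}\big)\le\eps\qquad\text{and}\qquad\Pr\big(\ip{a}{x}=0\big)\le\delta\ \text{ for every nonzero }a\in\R^q .
\]
\end{definition}

\begin{lemma}\label{lem:hide}
In time $\poly(n)$ we can construct a $\poly(n)$-time sampler for a distribution on $\Z^q\times\Z$, with $q\le n/2$. If the Exact Cover instance is solvable, then with probability at least $1/\poly(n)$ this distribution hides a vector $\beta$ from which a solution can be computed in time $\poly(n)$.
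\end{lemma}

\begin{lemma}\label{lem:general}
Suppose the distribution hides $\beta$, that $1\le q\le n/2$, and that $2n\le m\le n/(20\sqrt\delta)$. With probability at least $1-1/n^2$, the output of \textsc{DrawPoints} is a regression sample in general position, and $h_i=f_\beta(u_i)$ for all but $4\eps m$ indices.
\end{lemma}

\Proofof{Theorem \ref{thm:fit}}
Suppose an algorithm solves the exact fit problem at noise level $\eta$ with sample size $m$. If
\begin{equation}\label{eq:params}
4\eps\le\eta\qquad\text{and}\qquad m\le n/(20\sqrt\delta),
\end{equation}
then running it on the output of \textsc{DrawPoints} returns $f_\beta$, and hence $\beta$, with constant probability. We repeat the whole construction $\poly(n)$ times. We stop any run that exceeds its time bound, and we check every proposed solution. By Lemma \ref{lem:hide}, this solves Exact Cover in time $\poly(n)=N^{O(k)}$ with one-sided error. It remains to choose $k$ so that \eqref{eq:params} holds.

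For (a), $\eta$ is a constant and $m/n$ is bounded. As $k$ grows, $\eps$ and $\delta$ tend to zero, so a large constant $k$ works. The running time is then polynomial in $N$.

For (b), fix $\gamma\in(0,1)$ and let $k=\lceil N^\gamma\rceil$. Write $M\le N^{\alpha}$ with $\alpha$ an absolute constant, and let $c=\gamma/(200\alpha)$. For large $N$ we have $4\eps\le4N^{-\gamma k/100}\le n^{-c}$. Also $1/\delta$ is exponential in $k^{k/100}$, so it exceeds every fixed power of $n$. Thus \eqref{eq:params} holds for the algorithm that handles $\eta=n^{-c}$. Exact Cover is solved in time $2^{O(N^\gamma\log N)}$. Since $\gamma$ is arbitrary and Exact Cover is NP-complete, (b) follows. \qed

\Proofof{Theorem \ref{thm:reg}}
We show that an equivariant estimator that tolerates noise $\eta$ solves the exact fit problem. Let $(u_i,h_i)$ be an instance with solution $f$. The sample $X=(u_i,0)$ is in general position. For every rational $\lambda$, the sample
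\[
Y_\lambda=\big(u_i,\ \lambda(h_i-f(u_i))\big)_{i\le m}
\]
is an $\eta$-corruption of $X$ in which only responses have changed. The output on $Y_\lambda$ is distributed as $\lambda$ times the output on $Y_1$, and it has norm at most $B(X)$ with probability $1-1/n^2$. Letting $\lambda\to\infty$ shows that the output on $Y_1$ is zero with probability $1-1/n^2$. By equivariance, the output on $(u_i,h_i)$ is $f$ with the same probability. In our instances the coefficients of $f$ lie in $\{0,1\}$, so an approximation of the output can be rounded to $f$. \qed

\Proofof{Corollary \ref{cor:sparse}}
Given an exact fit instance, compute an $(m-n)\times m$ matrix $K$ whose kernel is the space of vectors $(g(u_i))_{i\le m}$ with $g$ affine. By general position, a nonzero vector of this space has at most $n-1$ zero entries. So every $m-n$ columns of $K$ are independent. The vector $e=(h_i-f(u_i))_{i\le m}$ has at most $\eta m$ nonzero entries, and $Ke=Kh$. From $e$ we obtain $f$ by solving a linear system. \qed

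\Proofof{Lemma \ref{lem:hide}}
Run \textsc{BuildCode}, and assume that the event of Theorem \ref{thm:code} holds. The tensor $\Lambda^*=(y^*)^{\otimes k}$ lies in $\code_k$, has entries in $\{0,1\}$, and has weight $w=N^k$. Let $q+1=\dim\code_k$. Compute $q+1$ positions in $[M]^k$ such that restriction to them is a bijection from $\code_k$ to $\R^{q+1}$. The tensor $\Lambda^*$ equals $1$ in at least one of them. Choose one position at random and number it $0$. With probability at least $1/n$, $\Lambda^*$ equals $1$ there, and we assume this as well.

Let $\Lambda^{(0)},\dots,\Lambda^{(q)}$ be the basis of $\code_k$ that restricts to the standard basis on these positions. Then
\[
\Lambda^*=\Lambda^{(0)}+\sum_{j=1}^q\beta_j\Lambda^{(j)}\qquad\text{for some }\beta\in\{0,1\}^q .
\]
So $\beta$ determines $\Lambda^*$. The diagonal of $\Lambda^*$ is $y^*$, and $z(y^*)$ is a solution.

Let $\pi$ be the power of two with $\eps/2<\pi w\le\eps$, and let $R$ be the least power of two above $e^{1/\eps}$. Draw a tensor $g$ with independent entries. Each entry is uniform on $[R]$ with probability $\pi$, and is zero otherwise. Put
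\[
r=\ip{\Lambda^{(0)}}{g},\qquad x_j=-\ip{\Lambda^{(j)}}{g}\quad(1\le j\le q),
\]
and multiply $(x,r)$ by a common denominator of the basis. Up to that factor, $r-\ip{\beta}{x}=\ip{\Lambda^*}{g}$. This is nonzero with probability at most $\pi w\le\eps$.

For $a\ne0$, the event $\ip ax=0$ is the event $\ip{\Lambda}{g}=0$, where $\Lambda=\sum_{j\ge1}a_j\Lambda^{(j)}$. This tensor is nonzero and vanishes in position $0$, so it is not a multiple of $\Lambda^*$. By Theorem \ref{thm:code}, its weight is at least $w/\eps^2$. The probability that $g$ vanishes on its whole support is at most $\exp(-\pi w/\eps^2)\le e^{-1/(2\eps)}$. Given that this does not happen, $\ip{\Lambda}{g}=0$ with probability at most $1/R$. The total is at most $\delta$. \qed

\Proofof{Lemma \ref{lem:general}}
Conditioning on $x_1\ne0$ at most doubles the probability of any event. So each index has $h_i\ne f_\beta(u_i)$ with probability at most $2\eps$. By a Chernoff bound, there are more than $4\eps m$ such indices with probability at most $e^{-2\eps m/3}$. Note that $\eps m\ge\sqrt n$, because $n\ge k^k$.

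Fix $n$ of the indices, and consider the $n\times n$ matrix with rows $(1,u_i)$. Its first $q$ columns consist of the vectors $x/x_1$. Expose these vectors one at a time. While their span is a proper subspace of $\R^q$, the next one falls in it with probability at most $2\delta$. If the final rank is below $q$, this has happened at least $n-q\ge n/2$ times, which has probability at most $2^n(2\delta)^{n/2}$.

If the rank is $q$, the determinant is a nonzero polynomial of degree at most $n$ in the appended integers. By the Schwartz--Zippel lemma, it vanishes with probability at most $n4^{-m}$. A union bound over the sets of $n$ indices shows that general position fails with probability at most
\[
\Big(\frac{em}{n}\cdot2\sqrt{2\delta}\Big)^n+n2^{-m}\le2^{-n}+n2^{-m}.
\]
The failure probabilities sum to at most $1/n^2$. \qed

\section{Mean and Covariance: Theorem \ref{thm:loc} and Theorem \ref{thm:agn}}

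Call a rational pair $(t,t_0)\in\Q^q\times\Q$ a \emph{$P$-hint} for $\beta$ if
\[
t\ne0\qquad\text{and}\qquad|t_0-\ip{\beta}{t}|\le2^{-P}\|t\|_\infty .
\]

\begin{lemma}\label{lem:hint}
Suppose there is a procedure that takes $P$ and a sampler for any distribution hiding some $\beta\in\{0,1\}^q$, with $2\le q\le n/2$, and returns a $P$-hint for $\beta$ with probability at least $1-4/n^2$. Suppose it runs in time polynomial in $n$, $P$ and the running time of the sampler. Then, for the sampler of Lemma \ref{lem:hide}, we can compute in time $\poly(n)$ two candidates, one of which is $\beta$ with probability at least $1/2$.
\end{lemma}

Given this lemma, it suffices to produce hints. The choice of $k$ and the conclusions (a) and (b) then follow exactly as in the proof of Theorem \ref{thm:fit}.

\Proofof{Theorem \ref{thm:loc}}
Assume \eqref{eq:params}, and let $(u_i,h_i)_{i\le m}$ be the output of \textsc{DrawPoints}. We may assume that the conclusion of Lemma \ref{lem:general} holds. Choose $s_1,\dots,s_m$ independently and uniformly from $[4^m]$, and let
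\[
X=(u_i,s_i)_{i\le m}.
\]
Any $n+1$ of the points $u_i$ satisfy a unique affine dependence, up to scaling. The corresponding points of $X$ lie on a hyperplane only if the $s_i$ satisfy it too, which has probability at most $4^{-m}$. So $X$ is in general position with probability at least $1-2^{-m}$. By \eqref{eq:bias}, we can compute an integer $B\ge\max(1,B(X))$ of polynomial bit length.

Let $\xi=2^{-P}/(2B(B+n))$. We run the estimator on
\[
Y=(u_i,\ h_i+\xi s_i)_{i\le m},
\]
and compute each entry of its output to within $\xi$. For the analysis, consider the invertible affine map
\[
\Phi(u,s)=(u,\ f_\beta(u)+\xi s).
\]
It sends the $i$th point of $X$ to the $i$th point of $Y$ whenever $h_i=f_\beta(u_i)$. So $Y=\Phi(X')$ for an $\eta$-corruption $X'$ of $X$. By equivariance, the output on $Y$ is distributed as the image under $\Phi$ of the output on $X'$. The latter obeys the bound $B$ with probability $1-1/n^2$.

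\emph{Location.} The output on $Y$ is a point $(\hat u,\hat h)$ with $|\hat h-f_\beta(\hat u)|\le\xi B$. Put
\[
t=(1,\hat u_1,\dots,\hat u_{q-1}),\qquad t_0=\hat h .
\]

\emph{Scatter.} The output on $Y$ is $S=GS'G^T$, where $G$ is the linear part of $\Phi$ and $B^{-1}I\preceq S'\preceq BI$. Its first column is given by
\[
S_{j1}=S'_{j1}\quad(j<n),\qquad S_{n1}=\sum_{j=2}^q\beta_jS'_{j-1,1}+\xi S'_{n1}.
\]
Put $t=(0,S_{11},\dots,S_{q-1,1})$ and $t_0=S_{n1}$.

In both cases $|t_0-\ip\beta t|\le\xi B$ and $\|t\|_\infty\ge1/B$. The computed approximations therefore satisfy $|t_0-\ip\beta t|\le\xi(B+n)$ and $\|t\|_\infty\ge1/(2B)$, so they form a $P$-hint. The total failure probability is at most $4/n^2$. \qed

\Proofof{Theorem \ref{thm:agn}}
Choose the constant $k$ so that $2\eps\le\eta$ and $5\delta\le\delta_0$. Take a distribution hiding $\beta$, and let $m\ge 2n$ be at least the number of samples that the algorithm uses. Let $\mathcal P$ be the law of one point $(u,h)$ produced by \textsc{DrawPoints}. Let $\dist$ be $\mathcal P$ conditioned on the hyperplane $L=\{h=f_\beta(u)\}$. This event has probability at least $1-2\eps\ge1-\eta$. So $\mathcal P=(1-\eta)\dist+\eta\mathcal Q$ for some distribution $\mathcal Q$.

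Any other hyperplane meets $L$ in the zero set of an affine function of $u$ that is not identically zero. If this function depends on an appended coordinate, the zero set has probability at most $4^{-m}$ under $\dist$. Otherwise the zero set is an event $\ip ax=0$ with $a\ne0$, and it has probability at most $4\delta$. So $\dist$ belongs to the class in the theorem, and the affine hull of its support is $L$.

The normal of $L$ spans the kernel of $\Sigma$. Hence the guarantee for the mean forces $\hat\mu\in L$, whatever the value of $B$. Writing $\hat\mu=(\hat u,\hat h)$, the pair $t=(1,\hat u_1,\dots,\hat u_{q-1})$, $t_0=\hat h$ is a $P$-hint for every $P$, and Lemma \ref{lem:hint} applies. The guarantee for the covariance forces $\ker\hat\Sigma=\ker\Sigma$. This reveals $\beta_2,\dots,\beta_q$, and we try both values of $\beta_1$. In either case Exact Cover is in RP, as in the proof of Theorem \ref{thm:fit}. \qed

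\Proofof{Lemma \ref{lem:hint}}
We use the following result \cite[Proposition 1.39]{LLL82}. Given rationals $\alpha_1,\dots,\alpha_\ell$ and a rational $\tau\in(0,1)$, one can find in polynomial time integers $p_1,\dots,p_\ell$ and $D$ with
\[
|p_j-D\alpha_j|\le\tau\ \text{ for all }j,\qquad 1\le D\le2^{\ell(\ell+1)/4}\tau^{-\ell}.
\]
Let $\ell=q+1$ and $\tau=1/(4\ell)$. Choose $P=O(q^2)$ so that $2^{-P}$ times the upper bound on $D$ is at most $1/4$. Obtain a $P$-hint and scale it so that $\|t\|_\infty=1$. Applying the result to $(t,t_0)$ gives $(p,p_0)\in\Z^q\times\Z$ with
\[
|p_0-\ip\beta p|\le\ell\tau+D2^{-P}\le\tfrac12 .
\]
The left side is an integer, so $p_0=\ip\beta p$. Since $\|t\|_\infty=1$, we have $p\ne0$. The entries of $p$ and $p_0$ have $O(q^2)$ bits, regardless of the bit length of the hint.

Choose $j$ with $p_j\ne0$, and replace each sample $(x,r)$ by
\[
x'=p_jx-x_jp,\qquad r'=p_jr-x_jp_0 .
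\]
The $j$th coordinate of $x'$ is zero. Delete it, and let $\beta'$ be $\beta$ with its $j$th coordinate deleted. Then
\[
r'-\ip{\beta'}{x'}=p_j\big(r-\ip\beta x\big).
\]
The map $x\mapsto x'$ is onto $\R^{q-1}$, so a nonzero linear form in $x'$ is a nonzero linear form in $x$. Hence the new distribution hides $\beta'$, with the same $\eps$ and $\delta$. The equation $p_0=\ip\beta p$ recovers $\beta$ from $\beta'$.

We repeat this until one unknown bit remains. Its two values give the two candidates. Each step adds $O(n^2)$ bits to the samples, so all samplers run in time $\poly(n)$. There are at most $n/2$ steps, and they all succeed with probability at least $1-2/n$. \qed

\section*{Open Questions}

Our exponent $c$ is very small, while efficient methods stop near $\eta=1/n$. It would be good to know whether noise $n^{-1+o(1)}$ is already intractable, and whether a polynomially small bound follows from $\mathrm{NP}\ne\mathrm{RP}$ alone. Our clean samples are in general position only in the exact sense, and they may be exponentially close to degenerate. We do not know whether the hardness persists when every thin slab contains few clean points. In particular, our results do not decide the question of \cite{LRV16}, whether Euclidean error $O(\eta^{3/4})$ for the mean can be achieved efficiently under bounded fourth moments.

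\end{document}
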